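\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,times}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\N}{\mathsf N}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1.} }
\newcommand{\pf}{\medskip\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{{\LARGE\sf Short-Range Spin Glasses: The Number and Weights of Pure States}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two theorems on metastates of the nearest-neighbor Edwards-Anderson
model, valid in every dimension $d\ge2$ and at every positive temperature.
The first counts pure states. For Gaussian couplings, all metastates have the
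same barycenter, and it is either a single flip-related pair or an
{\it atomless\/} mixture. Newman and Stein obtained uncountability under the
hypothesis that the metastate contains nontrivial mixed states. We remove
that hypothesis, and so settle the case of chaotic pairs.

The second theorem concerns the weights within a mixed state, for any
continuous coupling distribution. Each pure state pair carries an exponent
$x\in[0,1]$, and given the exponents the weights obey an explicit
stick-breaking law. Pairs with a common exponent have Poisson-Dirichlet
relative weights, as in mean-field theory. No multi-spin interaction is added
to the model. We do not prove that the exponent is constant.
\end{abstract}

\section{Introduction}

Our subject is the Edwards-Anderson (EA) model~\cite{EA75} on $\Z^d$, $d\ge2$,
at inverse temperature $0<\beta<\infty$. Its Hamiltonian is
\begin{equation}
H=-\sum_e J_e\sigma_e\,,
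\end{equation}
where $e=\{y,z\}$ runs over nearest-neighbor edges and
$\sigma_e=\sigma_y\sigma_z$. The couplings $J_e$ are independent with a common
continuous distribution $\nu$.

Mean-field theory describes the low-temperature phase as a mixture of
infinitely many pure states~\cite{MPV87}. Their weights have the
Poisson-Dirichlet law ${\rm PD}(x)$, $0<x<1$, obtained by normalizing and
ranking the points of a Poisson process of intensity
$u^{-1-x}du$~\cite{Ruelle87}. On a lattice, finite-volume Gibbs states need
not converge as the volume grows. One therefore works with a {\it
metastate\/} $\kappa_J$, a probability measure on the infinite-volume Gibbs
states $\Gamma$ for the couplings $J$~\cite{AW90,NS96}. The average of
$\Gamma$ under $\kappa_J$ is the {\it barycenter\/} $\rho_J$.

Newman and Stein~\cite[Theorem~1]{NS05} showed that if the periodic metastate
contains mixtures other than a single flip-related pair, then it involves
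uncountably many pure states. For metastates made of single pairs they gave a
heuristic argument against a countable infinity, and they observed that a
finite number larger than two had not been excluded. Their theorem does not
determine the weights in a mixture.

We strengthen their result in both respects. Theorem~1
(Sec.~\ref{sec:count}) says that for Gaussian couplings $\rho_J$ is a single
pair or has an atomless decomposition. Theorem~2 (Sec.~\ref{sec:weights})
says that for any continuous $\nu$ the weights, in size-biased order, are
$W_j=Y_j\prod_{i<j}(1-Y_i)$. Given the exponents $x_1,x_2,\dots$ of the pairs,
the $Y_j$ are independent with laws ${\rm Beta}(1-x_j,\,x_1+\dots+x_j)$. The two
proofs are independent. Sec.~\ref{sec:open} describes what they leave open.

\section{Scenarios for the Low-Temperature Phase}

\subsection{Informal Description}

Three scenarios are usually considered~\cite{NS05}. In the scaling/droplet
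picture there is one pair of pure states. In the chaotic pairs picture each
$\Gamma$ is one pair, but the pair varies with $\Gamma$. In the replica
symmetry breaking picture each $\Gamma$ is a mixture of many pairs.

When the $\Gamma$'s are nontrivial mixtures, the decomposition of $\rho_J$ is
known to be atomless~\cite{NRS22,NS24}. For chaotic pairs, the
review~\cite{NRS22} notes that finitely or countably many pairs remain
permitted, and records the question as open.

As for the weights, Newman and Stein~\cite{NS10} excluded nontrivial mixtures
with a finite, nonzero number of atoms, and Arguin, Newman and
Stein~\cite{ANS15} argued for the mean-field law. Both papers take equality of
self-overlaps as a hypothesis. Newman, Read and Stein~\cite{NRS23} proved that
all pure states in a $\Gamma$ agree on macroscopic observables
(``single-replica equivalence''). Their proof needs a random coupling for
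every even product of spins, and so excludes the EA model. For such mixed
$p$-spin models Read~\cite{Read24} proved that countably infinite
decompositions have Poisson-Dirichlet weights. His is the closest earlier
result to Theorem~2.

For the EA model itself one has stochastic stability~\cite{AD11}, and those
Ghirlanda-Guerra identities~\cite{GG98} that are linear in the edge
overlap~\cite{Ch09}. Nonlinear identities have been obtained after perturbing
the Hamiltonian~\cite{CMS13}, or in the limit $d\to\infty$~\cite{ALMP}.

\subsection{Metastates and Replicas}

By a {\it state\/} we mean a flip-invariant probability measure $\Gamma$ on
$\{-1,1\}^{\Z^d}$, and $\Gamma(g)$ is the expectation of $g$. States form a
compact metrizable space $\cP$. A {\it pair\/} is a state
$\alpha=\frac12(\rho+\bar\rho)$, where $\rho$ is a pure Gibbs state and
$\bar\rho$ is its global flip. We allow $\rho=\bar\rho$.

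We use three facts from~\cite[Ch.~7]{Georgii}. A flip-invariant Gibbs state
has a unique decomposition $\Gamma=\int\alpha\,w_\Gamma(d\alpha)$ into pairs.
There is a jointly measurable map $\pi_J(\sigma)$, the limit of symmetrized
finite-volume Gibbs states with boundary condition $\sigma$, such that
$\pi_J(\sigma)=\alpha$ for $\alpha$-a.e.\ $\sigma$, for every pair $\alpha$.
Finally, pairs cluster: ${\rm Cov}_\alpha(g,\sigma_e)\to0$ as $e\to\infty$ for
every even local $g$.

For finitely supported $t=(t_e)$, put
\[
\psi_t=\exp\Big(\sum_e t_e\sigma_e\Big),\qquad
\Gamma^t(g)=\Gamma(g\psi_t)/\Gamma(\psi_t)\,.
\]
This transformation takes Gibbs states and pairs for $J$ to Gibbs states and
pairs for $J+t/\beta$. It multiplies the weight of $\alpha$ by
$\alpha(\psi_t)/\Gamma(\psi_t)$. Since
$\Gamma^t(\sigma_e)=\partial_{t_e}\log\Gamma(\psi_t)$, uniqueness of Laplace
transforms gives the following.

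\medskip\noindent
(L) If $\Gamma^t(\sigma_e)=\Gamma'^{\,t}(\sigma_e)$ for every finite edge set
$F$, all $e\in F$ and a.e.\ $t\in\R^F$, then $\Gamma=\Gamma'$.
\medskip

Let $\omega$ consist of $J$ and one or more states. We write $\omega^{(F)}$
for the result of setting the couplings in a finite set $F$ to zero and
transforming the states accordingly. Then $\omega$ and $(J_F,\omega^{(F)})$
determine each other. A {\it metastate\/} is the conditional law $\kappa_J$ of
$\Gamma$ given $J$, under a joint law such that:
\begin{itemize}
\item[(M1)] $J$ is i.i.d.\ with law $\nu$, and $\Gamma\in\cP$ is a.s.\ a Gibbs
state for $J$;
\item[(M2)] the law of $(J,\Gamma)$ is translation invariant;
\item[(M3)] for every finite $F$, $J_F$ is independent of $(J,\Gamma)^{(F)}$.
\end{itemize}
Condition (M3) is the usual covariance under local changes of the couplings.
Periodic metastates have all three properties~\cite{AW90,NS96}.

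Given $(J,\Gamma)$, let $\alpha_1,\alpha_2,\dots$ be independent samples from
$w_\Gamma$, and write $\alpha=\alpha_1$. Let $\Omega_n$ be the probability
space of $\omega=(J,\Gamma,\alpha_1,\dots,\alpha_n)$. The conditional law of
$\alpha$ given $J$ is $\bar w_J=w_{\rho_J}$. By (M3), the law of
$(J_F,\omega^{(F)})$ is equivalent to the product of its marginals.

Suppose that $T$ applies an invertible $\nu^F$-preserving map to $J_F$ while
holding $\omega^{(F)}$ fixed. Let $t$ be $\beta$ times the resulting change in
the couplings. Then for bounded $G$ on $\Omega_n$,
\begin{equation}\label{cv}
\E[G]=\E[(G\circ T)\,\ell]\,,\qquad
\ell=\prod_{i=1}^n\frac{\alpha_i(\psi_t)}{\Gamma(\psi_t)}\,.
\end{equation}
Indeed, $T$ preserves the law of $(J,\Gamma)$, and $\ell$ accounts for the
change of weights.

\section{Counting the Pure States}
\label{sec:count}

In this section $\nu$ is the standard Gaussian. The heuristic argument
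of~\cite{NS05} is that $\rho_J$ should weight its pure states equally, which
cannot be done on a countably infinite set. We first prove the equal
weighting, and then exclude finite sets with more than one pair.

\subsection{Uniqueness of the Barycenter}

Gaussian couplings, conditioned on one spin configuration, have a strongly
log-concave law. We take this observation from Aronow, Lopatto, Marinari and
Parisi~\cite{ALMP}, who cite earlier uses of it. We combine it with the known
principle that Gaussian concentration forces uniqueness of invariant Gibbs
measures~\cite{CMRU}.

Call a law $\lambda$ of $(J,\sigma)$ {\it admissible\/} if $J$ is i.i.d.\
standard Gaussian, the law of $\sigma$ given $J$ is a Gibbs measure for $J$,
and $\lambda$ is invariant under $(k\Z)^d$ for some $k\ge1$.

\stmt{Lemma 1} There is at most one admissible law.

\pf Let $\Lambda$ be a cube, $F$ its set of edges, and $\partial F$ the set of
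edges with exactly one endpoint in $\Lambda$. Let $\lambda_\Lambda$ be the law
of $(J_F,\sigma_\Lambda)$ with free boundary conditions. For given $J$, the
marginal on $\Lambda$ of any Gibbs measure has density at most
$\exp(2\beta\sum_{e\in\partial F}|J_e|)$ with respect to the free one. So the
relative entropy of the corresponding marginal of $\lambda$ with respect to
$\lambda_\Lambda$ is at most $2\beta|\partial F|$.

Put $\hat J_e=J_e\sigma_e$. The free partition function satisfies
$Z_\Lambda(J)=Z_\Lambda(\hat J)$. Under $\lambda_\Lambda$, therefore,
$\sigma_\Lambda$ is uniform and independent of $\hat J$, and $\hat J$ has
density proportional to
\[
\exp\Big(-\tfrac12\sum_{e\in F}\hat J_e^2+\beta\sum_{e\in F}\hat J_e
-\log Z_\Lambda(\hat J)\Big).
\]
Since $\log Z_\Lambda$ is convex, the Bakry-\'Emery criterion and Herbst's
argument~\cite{Ledoux} give $\log\E e^{s(g-\E g)}\le s^2\|g\|_{\rm Lip}^2/2$ for
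Lipschitz functions $g(\hat J)$.

Let $f(\hat J,\sigma)$ be bounded, local and Lipschitz in $\hat J$. Let
$f_\Lambda$ be the average of those of its $(k\Z)^d$-translates that are
supported in $\Lambda$. As a function of $\hat J$, $f_\Lambda$ has Lipschitz
constant $O(|\Lambda|^{-1/2})$. At fixed $\hat J$, one spin changes it by
$O(|\Lambda|^{-1})$. Apply the preceding bound at fixed $\sigma$, and then the
bounded differences inequality in $\sigma$. This gives
\[
\log\lambda_\Lambda\big(e^{s(f_\Lambda-\lambda_\Lambda(f_\Lambda))}\big)
\le Cs^2/|\Lambda|\qquad(s\in\R).
\]
As $\lambda(f_\Lambda)=\lambda(f)$, the entropy inequality yields
$s(\lambda(f)-\lambda_\Lambda(f_\Lambda))\le2\beta|\partial F|+Cs^2/|\Lambda|$.
Optimizing over $s$,
\[
|\lambda(f)-\lambda_\Lambda(f_\Lambda)|^2\le8\beta C\,|\partial F|/|\Lambda|
\longrightarrow0\,.
\]
Two admissible laws have a common period $k$, so they agree on every such
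$f$. \eop

Sampling $\sigma$ from $\alpha$ produces an admissible law, whatever the
metastate. Hence $\rho_J$ and $\bar w_J$ do not depend on the metastate.

Now let $A$ be an event concerning $(J,\alpha)$ that is invariant under
$(k\Z)^d$, with $\Pp(A)>0$. By ergodicity of the couplings, $\Pp(A\mid J)$ is
constant. Conditioning on $A$ therefore produces an admissible law, which must
be the original one. Since $\alpha=\pi_J(\sigma)$, we get
$\Pp(A)=\Pp(A\mid A)=1$. We refer to this as the {\it zero-one law}.

In particular the translation-invariant function $\bar w_J(\{\alpha\})$ is
a.s.\ constant. So either $\bar w_J$ is a.s.\ atomless, or it is a.s.\ uniform
on $N$ pairs for some fixed finite $N$.

\subsection{Finitely Many Pairs}

The zero-one law does not by itself force $N=1$, because there may be no
translation-covariant way to select one of the $N$ pairs. We show that each
pair inherits from $\rho_J$ its stability under a small change of all the
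couplings. The tool is the Ornstein-Uhlenbeck semigroup, used much as in the
theory of disorder chaos~\cite{Ch14}.

\stmt{Lemma 2} If $\bar w_J$ is uniform on $N$ pairs, then $N=1$.

\pf List the pairs in uniformly random order, and let
$\omega=(J,\alpha^1,\dots,\alpha^N)$. After the couplings in $F$ are switched
off, $\bar w_J$ becomes equivalent to $\E[w_{\Gamma^{(F)}}\mid J]$. By (M3) this
measure, and hence its set of atoms, depends only on the couplings outside
$F$. Thus $J_F$ is independent of $\omega^{(F)}$.

Let $\N_e$ be the Gaussian number operator $-\partial_e^2+J_e\partial_e$,
acting on $J_e$ at fixed $\omega^{(\{e\})}$. These operators commute and have
spectrum $\{0,1,2,\dots\}$. Put $\N_F=\sum_{e\in F}\N_e$ and
\[
\cD_{F,s}(f,g)=\E\big[f\,(1-e^{-s\N_F})g\big]
=\int_0^se^{-u}\,\E\big[\nabla f\cdot e^{-u\N_F}\nabla g\big]\,du\,.
\]
The second expression is valid for functions that are smooth in $J_F$ with
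bounded derivatives.

Write $m^i_e=\alpha^i(\sigma_e)$. At fixed $\omega^{(F)}$, the matrix
$(\partial_{e'}m^i_e)_{e,e'\in F}$ is $\beta$ times a covariance matrix, so it
is positive semidefinite. The operator $e^{-u\N_F}$ is an average and
preserves this property. A product of two positive semidefinite matrices has
nonnegative trace. Therefore $\sum_{e\in F}\cD_{F,s}(m^i_e,m^j_e)\ge0$ for all
$i,j$. Since $\sum_im^i_e=N\rho_J(\sigma_e)$,
\begin{equation}\label{stable}
\sum_{e\in F}\cD_{F,s}(m^1_e,m^1_e)\le
N^2\sum_{e\in F}\cD_{F,s}\big(\rho_J(\sigma_e),\rho_J(\sigma_e)\big)
\le N^2|F|\,\delta(s)\,.
\end{equation}
Here $\delta(s)$ does not depend on $F$ and tends to $0$ with $s$. This is
because $\rho_J(\sigma_e)$ is a function of $J$ alone, and so has a Hermite
expansion in $J$.

Let $\zeta_e$ be the joint spectral measure of $m^1_e$ for the family
$(\N_{e'})$. It is a finite measure on sequences $(n_{e'})$, and
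\[
\cD_{F,s}(m^1_e,m^1_e)=\int\Big(1-\exp\big(-s\textstyle\sum_{e'\in F}n_{e'}\big)\Big)
\,d\zeta_e
\]
increases with $F$. Fix $e$ and a finite $F_0$, and let $F$ in (\ref{stable})
be the edge set of a large cube. A fraction $1/d-o(1)$ of its edges are
translates of $e$ for which the same translate of $F_0$ lies in $F$. Hence
$\cD_{F_0,s}(m^1_e,m^1_e)\le dN^2\delta(s)$. Letting $F_0$ increase and then
$s\to0$ shows that $\zeta_e$ is carried by finitely supported sequences.

Consequently $m^1_e$ is an $L^2$-sum of joint eigenfunctions. Each is a
polynomial in $J$ times a function of $(J,\alpha^1)$ that is annihilated by all
the $\N_{e'}$. Functions of the latter kind are those measurable with respect
to the $\sigma$-field $\mathcal T$ of events in $\sigma(J,\alpha^1)$ that are
determined by $\omega^{(F)}$ for every finite $F$.

For $A\in\mathcal T$, the probability $\Pp(A\mid J)$ is constant by
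Kolmogorov's zero-one law, and it is a multiple of $1/N$. So $\mathcal T$ has
finitely many atoms. Translations permute them, so each is invariant under
some $(k\Z)^d$. By the zero-one law of the previous subsection, $\mathcal T$ is
trivial.

Thus $m^1_e$ is a function of $J$. As the ordering was uniform,
$m^i_e=m^1_e$ a.s.\ for all $i$ and $e$. For a.e.\ $\omega^{(F)}$ this holds for
a.e.\ $J_F$, and (L) gives $\alpha^i=\alpha^1$. \eop

\subsection{Pairs and Mixtures Cannot Coexist}

Suppose that in some metastate $\Gamma$ is a single pair with positive
probability. Conditioning on this event gives another metastate, in which
$\ell=1$ in (\ref{cv}). The law of $(J,\alpha)$ is then invariant under the map
$T$ that reverses the sign of $J_e$.

This law is the same for all metastates. So for any metastate, (\ref{cv}) with
$n=1$ gives $\E[\ell\mid J,\alpha]=1$. Also $\E[\ell\mid J,\Gamma]=1$. Now
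$\log\ell=\log\alpha(\psi_t)-\log\Gamma(\psi_t)$ is a function of $(J,\alpha)$
minus a function of $(J,\Gamma)$. Hence $\E[(\ell-1)\log\ell]=0$, and $\ell=1$
a.s. This says that $\alpha(\sigma_e)=\Gamma(\sigma_e)$ a.s., for every $e$. By
(L), $\Gamma=\alpha$. We have now proved:

\stmt{Theorem 1} Consider the EA model with Gaussian couplings, $d\ge2$ and
$0<\beta<\infty$. All metastates have the same barycenter $\rho_J$, and every
translation-invariant function of $(J,\alpha)$ is a.s.\ constant. Exactly one
of the following holds, almost surely and for all metastates at once:
\begin{itemize}
\item[(i)] $\rho_J$ is a single pair, and $\Gamma=\rho_J$;
\item[(ii)] the decomposition of $\rho_J$ is atomless, and $\Gamma$ is a single
pair;
\item[(iii)] the decomposition of $\rho_J$ is atomless, and $\Gamma$ is not a
single pair.
\end{itemize}

A metastate that involves more than one pair thus involves a continuum of
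them. The theorem also extends single-replica equivalence~\cite{NRS23} to the
Gaussian EA model. For example, the self-overlap takes one value over all the
pure states of all the $\Gamma$'s.

\section{Weights in Mixed States}
\label{sec:weights}

We return to an arbitrary continuous $\nu$. Let $\cI_n$ be the $\sigma$-field
of translation-invariant events in $\Omega_n$. Call such an event {\it
macroscopic\/} if it is a.s.\ determined by $\omega^{(\{e\})}$ for every $e$.
Macroscopic events form a $\sigma$-field $\cM_n$. We define the {\it
exponent\/} of $\alpha$ by
\begin{equation}\label{exponent}
x=x(J,\Gamma,\alpha)=1-\E\big[w_\Gamma(\{\alpha\})\mid\cM_1\big]\,.
\end{equation}

Our aim is the Ghirlanda-Guerra identity for the indicator of
$D=\{\alpha_1=\alpha_2\}$. In mean-field theory this is the identity that leads
to Poisson-Dirichlet weights~\cite{Tal10}. Nearest-neighbor couplings directly
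supply only identities that are linear in the edge correlations of a replica.
We shall show by duality that, if enough coefficients are allowed, these
linear identities imply the one we want.

\subsection{Remote Changes of the Couplings}

Fix an ergodic invertible $\nu$-preserving map $U$. One is obtained by
transporting an irrational rotation of the circle by the distribution function
of $\nu$. By Poincar\'e recurrence, for $\nu$-a.e.\ $a$ the numbers $U^ja-a$,
$j\ge1$, are nonzero and accumulate at $0$.

Let $T_e$ replace $J_e$ by $UJ_e$ at fixed $\omega^{(\{e\})}$, and put
$t_e=\beta(UJ_e-J_e)$. The maps $T_e$ commute. Since $U$ is ergodic, an event
in $\cI_n$ is macroscopic exactly when it is invariant under every $T_e$. By
(\ref{cv}), for $B\subset\Omega_n$ and $b>0$,
\begin{equation}\label{equi}
\Pp(T_e^{\pm1}B)\le e^{2nb}\,\Pp(B)+\Pp(|t_e|>b)\,,
\end{equation}
and the right side does not depend on $e$.

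Let $F_L$ be the edge set of the cube of side $L$ centered at the origin. On
$L^\infty(\Omega_1)$ put $\Pi_LG=|F_L|^{-1}\sum_{e\in F_L}G\circ T_e$. For each
$g\in L^1$, the functionals $G\mapsto\E[g\,\Pi_LG]$ have uniformly integrable
densities, by (\ref{equi}). The Dunford-Pettis theorem and a diagonal argument
give a sequence of $L$'s along which $\Pi_LG\to\Pi G$ weak-$*$ for all $G$, with
$\Pi$ weak-$*$ continuous. We fix this sequence. The operator $\Pi$ is
positive, preserves constants, and commutes with translations and with each
$T_e$. It plays the role of the stochastic stability evolutions
of~\cite{AD11,Read24}.

Call a bounded function $G$ on $\Omega_n$ {\it robust\/} if, along our sequence,
\[
|F_L|^{-1}\sum_{e\in F_L}\E|G\circ T_e-G|\longrightarrow0\,.
\]

\stmt{Lemma 3}
(a) The robust functions are the bounded measurable functions of a
$\sigma$-field $\cH_n$. It is preserved by translations and by $T_e^{\pm1}$,
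contains $\sigma(J,\alpha_1,\dots,\alpha_n)$, and satisfies
$\cH_n\cap\cI_n=\cM_n$.

(b) If $h\in L^\infty(\cH_n)$, then $\E[h\mid\cI_n]$ is macroscopic. If
$f\in L^1(\cI_n)$ and $k\le n$, then $\E[f\mid\cH_k]=\E[f\mid\cM_k]$.

(c) If $h\in L^\infty(\cH_1)$, then $\Pi(hG)=h\,\Pi G$. If $\Pi G=G$, then $G$ is
robust.

\pf (a) Robust functions form an algebra. By (\ref{equi}) it is closed under
bounded convergence in probability, so it is $L^\infty$ of a $\sigma$-field.
Commutativity and (\ref{equi}) give invariance under $T_e^{\pm1}$. Translation
invariance holds because translating $F_L$ changes a vanishing fraction of it.

Bounded local functions of $J$ are robust. For even local $g$,
\[
|\alpha_i(g)\circ T_e-\alpha_i(g)|\le e^{2|t_e|}\,
|{\rm Cov}_{\alpha_i}(g,\sigma_e)|\,,
\]
so $\alpha_i(g)$ is robust by clustering. If $G$ is translation invariant,
$\E|G\circ T_e-G|$ depends only on the direction of $e$. Such a $G$ is
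therefore robust if and only if it is macroscopic.

(b) By the mean ergodic theorem, $\E[h\mid\cI_n]$ is a limit of averages of
translates of $h$, so it is robust. For $h\in L^\infty(\cH_k)$, averaging over
translations gives $\E[fh]=\E[f\,\E(h\mid\cI_k)]$. As $\E(h\mid\cI_k)$ is
macroscopic, this equals $\E[\E(f\mid\cM_k)\,h]$.

(c) The first statement is immediate from the definition of robustness. The
second is a version of the Choquet-Deny argument. Let $\Pi G=G$ and
$G_e=G\circ T_e-G$. The average of $G_e^2$ over $F_L$ converges weak-$*$ to
$V=\Pi(G^2)-G^2\ge0$. Since $\Pi G_e=G_e$, Jensen's inequality gives
$\Pi(G_e^2)\ge G_e^2$, and therefore $\Pi V\ge V$. For every $m$,
\[
mV\le\sum_{j=0}^{m-1}\Pi^jV=\Pi^m(G^2)-G^2\le\|G\|_\infty^2\,.
\]
So $V=0$, and $G$ is robust. \eop

\subsection{Linear Identities}

For $K\in L^1(\cM_2)$ write $K_{ij}=K(J,\Gamma,\alpha_i,\alpha_j)$. Let $\cV$ be
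the closed subspace of those $K$ for which
\begin{equation}\label{gg}
\E\Big[f\Big(nK_{1,n+1}-\sum_{i=2}^nK_{1i}\Big)\Big]
=\E\big[f\,\E(K_{12}\mid\cM_1)\big]
\end{equation}
for all $n\ge1$ and $f\in L^\infty(\cM_n)$. For $h\in L^\infty(\cH_1)$ and even
local $g$, put
\[
K^{h,g}=\E[h\,\alpha_2(g)\mid\cI_2]\,.
\]
This function is macroscopic by Lemma~3. The next proof differentiates an
invariant quantity with respect to one coupling, as in~\cite{NRS23}.

\stmt{Lemma 4} $K^{h,\sigma_e}\in\cV$ for every $h\in L^\infty(\cH_1)$ and every
edge $e$.

\pf If $f$ is $\cM_1$-measurable, both sides of (\ref{gg}) equal $\E[fK_{12}]$.
We may therefore assume $\E[f\mid\cM_1]=0$, so that $\E[f\mid\cH_1]=0$.

Apply (\ref{cv}) with $T=T_e^j$ and $G=f\cdot(h'\circ T^{-1})$, where
$h'\in L^\infty(\cH_1)$ is arbitrary. Since $f\circ T=f$, we obtain
$\E[f(\ell-1)\mid\cH_1]=0$. With $t=\beta(U^jJ_e-J_e)$, we have for $|t|\le1$
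\[
|\ell-1-t\Delta|\le C_nt^2,\qquad
\Delta=\sum_{i=1}^n\alpha_i(\sigma_e)-n\Gamma(\sigma_e)\,.
\]
The values of $t$ are $\cH_1$-measurable, nonzero, and accumulate at $0$ as $j$
varies. Hence $\E[f\Delta\mid\cH_1]=0$.

Multiply by $h$ and take expectations. The term $i=1$ vanishes, because
$h\,\alpha_1(\sigma_e)$ is robust. Replace $\Gamma(\sigma_e)$ by
$\alpha_{n+1}(\sigma_e)$, and average over translations. This shows that the
left side of (\ref{gg}) is zero, and so is the right side. \eop

\subsection{Covariant Averages}

A conditional average of $\alpha_2$ need not transform simply when a coupling
changes. The next lemma represents it as a mixture of states that do.

\stmt{Lemma 5} Let $0\le\mu\le1$ be $\cM_2$-measurable. There is an
$\cH_1$-measurable family $(Q_\omega)_{\omega\in\Omega_1}$ of finite positive
measures on $\cP$ such that, almost surely:

(a) $\int\Gamma'(g)\,Q_\omega(d\Gamma')=\E[\mu\,\alpha_2(g)\mid\cH_1]$ for all
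local $g$;

(b) $Q_{T_e\omega}$ is the image of $Q_\omega$ under
$\Gamma'\mapsto\Gamma'^{\,t}$, where $t$ equals $t_e$ on $e$ and vanishes
elsewhere.

\pf {\it Construction.} For $S\in\cM_2$, let $w(S)$ be the $w_\Gamma$-measure of
$\{\gamma:(\omega,\gamma)\in S\}$. Let $\Gamma_S$ be the average of $\gamma$
under $w_\Gamma$ conditioned on this set, with $\Gamma_S=\Gamma$ if $w(S)=0$.
Because $S$ is macroscopic, $\Gamma_S\circ T_e=(\Gamma_S)^t$, and the event
$\{w(S)>0\}$ is macroscopic. So $p_S=\E[w(S)\mid\cM_1]$ vanishes off that event.

Choose a sequence $(h_i)$ that is $L^1$-dense in the unit ball of
$L^\infty(\cH_1)$. Enumerate the even products of spins, including the empty
one, as $(g_j)$. Take a finite partition $\mathcal S_m\subset\cM_2$ such that on
each cell $\mu$ and the $K^{h_i,g_j}$, $i,j\le m$, vary by at most $1/m$. Let
$\mu_S$ be a value of $\mu$ on $S$. For $\phi\in C(\cP)$ define
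\[
Q^m(\phi)=\sum_{S\in\mathcal S_m}\mu_S\,p_S\,\bar\Pi_m[\phi(\Gamma_S)]\,,\qquad
\bar\Pi_m=\frac1m\sum_{j=0}^{m-1}\Pi^j\,.
\]
As $\sum_Sp_S=1$, these are positive contractions from $C(\cP)$ to
$L^\infty(\Omega_1)$. Along a subsequence, $Q^m(\phi)\to Q(\phi)$ weak-$*$ for
all $\phi$. By Lemma~3(c),
$\|\Pi Q^m(\phi)-Q^m(\phi)\|_\infty\le2\|\phi\|_\infty/m$. So
$\Pi Q(\phi)=Q(\phi)$, and $Q(\phi)$ is robust. The Riesz representation
theorem now gives $Q_\omega$.

{\it Proof of (b).} Let $\phi_s$ be $\phi$ composed with the transformation by
$s$ on the edge $e$. The map $s\mapsto\phi_s$ is continuous into $C(\cP)$, and
\[
Q^m(\phi)\circ T_e=\sum_S\mu_S\,p_S\,\bar\Pi_m[\phi_{t_e}(\Gamma_S)]\,.
\]
The event $\{|t_e-s|\le\epsilon\}$ belongs to $\cH_1$, so its indicator commutes
with $\bar\Pi_m$. On this event, the last display differs from $Q^m(\phi_s)$ by
at most $\sup_{|s'-s|\le\epsilon}\|\phi_{s'}-\phi_s\|_\infty$. The bound passes
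to the limit. Using all rational $s$ and $\epsilon$, we get
$Q_{T_e\omega}(\phi)=Q_\omega(\phi_{t_e})$.

{\it Proof of (a).} The functional $G\mapsto\E[\bar\Pi_mG]$ is positive,
weak-$*$ continuous and translation invariant, and it agrees with $\E$ on
robust functions. It therefore has a translation-invariant density $r_m\ge0$
with $\E[r_m\mid\cH_1]=1$. Put $\xi_S=r_mp_S1_S/w(S)$. This function on
$\Omega_2$ is nonnegative and translation invariant, is supported on $S$, and
has mean $\E[p_S]=\Pp(S)$. For $h=h_i$ and $g=g_j$,
\[
\E\big[h\,p_S\,\bar\Pi_m[\Gamma_S(g)]\big]=\E[r_m\,p_S\,h\,\Gamma_S(g)]
=\E[\xi_S\,h\,\alpha_2(g)]=\E[\xi_SK^{h,g}]\,.
\]
Multiply by $\mu_S$ and sum over $S$. By the choice of $\mathcal S_m$, the result
is
\[
\E[\mu K^{h,g}]+O(1/m)=\E[\mu\,h\,\alpha_2(g)]+O(1/m)\,.
\]
Letting $m\to\infty$ proves (a) for even $g$. For odd $g$ both sides vanish.
\eop

\subsection{Detecting One State from Edge Correlations}

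So far we have not used the connectivity of the lattice. It enters through the
following deterministic fact.

\stmt{Lemma 6} Let $\Theta$ be a finite signed measure on $\cP$ such that
\begin{equation}\label{null}
\int\Gamma'^{\,t}(\sigma_e)\,\Theta(d\Gamma')=0
\end{equation}
for every edge $e$ and every finitely supported $t$. Then $\Theta(\{\alpha\})=0$
for each $\alpha\in\cP$ that gives positive probability to all cylinders.

\pf Fix $e$ and $t$, and let $\theta$ be the image of $\Theta$ under
$\Gamma'\mapsto y=\Gamma'^{\,t}(\sigma_e)$. Adding $s$ to $t_e$ replaces $y$ by
\[
\frac{y+z}{1+zy}=y+(1-y^2)\sum_{k\ge1}z^k(-y)^{k-1},\qquad z=\tanh s\,.
\]
By (\ref{null}), all moments of $(1-y^2)\,\theta(dy)$ vanish. So $\theta$
vanishes on $(-1,1)$, and in particular
\begin{equation}\label{level}
\Theta\{\Gamma':\Gamma'^{\,t}(\sigma_e)=\alpha^t(\sigma_e)\}=0\,.
\end{equation}

Let $\Lambda$ be a cube with an even number of sites per side, and let $F$ be
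its edge set. Since $d\ge2$, $\Lambda$ has a Hamiltonian cycle $v_1,\dots,v_n$.
(It contains a spanning rectangular grid with an even side.) Take
$e=\{v_n,v_1\}$, and let $B_\Lambda$ be the set of $\Gamma'$ with
$\Gamma'^{\,t}(\sigma_e)=\alpha^t(\sigma_e)$ for all $t\in\R^F$.

If $\Gamma'\notin B_\Lambda$, analyticity shows that equality holds only for a
Lebesgue-null set of $t$. By Fubini's theorem there is a $t$ for which the set
in (\ref{level}) differs from $B_\Lambda$ by a $|\Theta|$-null set. Hence
$\Theta(B_\Lambda)=0$.

We claim that $B_\Lambda$ is the set of states that agree with $\alpha$ on
$\Lambda$. Such states clearly belong to it. Conversely, let
$\Gamma'\in B_\Lambda$. Fix $\tau\in\{-1,1\}^\Lambda$ and $1\le i<n$, and let
$\tau'$ be $\tau$ flipped on $v_1,\dots,v_i$. Put $t_{e'}=b\,\tau_{e'}$ on all
edges $e'$ of the cycle except $e$ and $\{v_i,v_{i+1}\}$, and $t=0$ elsewhere.
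As $b\to\infty$, $\psi_t/\max\psi_t$ tends to the indicator of
$\{\sigma_\Lambda\in\{\pm\tau,\pm\tau'\}\}$. Since $\tau'_e=-\tau_e$, the identity
$\Gamma'(\sigma_e\psi_t)\,\alpha(\psi_t)=\alpha(\sigma_e\psi_t)\,\Gamma'(\psi_t)$
becomes
\[
\Gamma'(\sigma_\Lambda=\tau)\,\alpha(\sigma_\Lambda=\tau')
=\Gamma'(\sigma_\Lambda=\tau')\,\alpha(\sigma_\Lambda=\tau)\,.
\]
The ratio of the two marginals is thus invariant under flipping any initial
segment of the cycle. Together with the global flip, these flips generate all
flips in $\Lambda$. So the ratio is constant, which proves the claim.

As $\Lambda$ increases to $\Z^d$, the sets $B_\Lambda$ decrease to $\{\alpha\}$.
\eop

\stmt{Lemma 7} $1_D\in\cV$.

\pf Suppose not. By the Hahn-Banach theorem there is an $\cM_2$-measurable
$\mu$, with $|\mu|\le1$, that annihilates $\cV$ and has $\E[\mu1_D]\ne0$. By
Lemma~4,
\[
\E[\mu\,\alpha_2(\sigma_e)\mid\cH_1]=0\qquad\mbox{for every }e.
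\]
The function $a=\E[\mu1_D\mid\cH_1]$ is macroscopic by Lemma~3(b), and
$\E[a]\ne0$. Let $Q^+$ and $Q^-$ be given by Lemma~5 for the positive and
negative parts of $\mu1_{D^c}$, and put
\[
\Theta_\omega=Q^+_\omega-Q^-_\omega+a\,\delta_\alpha\,.
\]
By Lemma~5(a), $\Theta_\omega$ satisfies (\ref{null}) at $t=0$, almost surely.

Apply this at the images of $\omega$ under products of the $T_{e'}$, and use
Lemma~5(b). We obtain (\ref{null}) for all finitely supported $t$ with entries
of the form $\beta(U^jJ_{e'}-J_{e'})$, $j\ge0$. For each $e'$ these entries
accumulate at $0$. The integral in (\ref{null}) is real analytic in any finite
set of entries. Extending one entry at a time, we get (\ref{null}) for all $t$.
Lemma~6 now gives $(Q^+_\omega+Q^-_\omega)(\{\alpha\})\ge|a|$.

On the other hand, let $C_\omega=\{\sigma:\pi_J(\sigma)=\alpha\}$. Then
$\alpha(C_\omega)=1$, while $\alpha_2(C_\omega)=0$ on $D^c$. The set
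$\{(\omega,\sigma):\sigma\in C_\omega\}$ is measurable for the product of
$\cH_1$ and the Borel $\sigma$-field. So Lemma~5(a) extends to it by the monotone
class theorem, and
\[
\E|a|\le\E\int\Gamma'(C_\omega)\,(Q^+_\omega+Q^-_\omega)(d\Gamma')
=\E\big[|\mu|1_{D^c}\,\alpha_2(C_\omega)\big]=0\,.
\]
This contradicts $\E[a]\neq0$. \eop

\subsection{The Law of the Weights}

Let $n_j$ be the number of $i\le n$ with $\alpha_i=\alpha_j$. Take $K=1_D$ in
(\ref{gg}), and use Lemma~3(b) and the symmetry between replicas. For $j\le n$
this gives
\begin{equation}\label{rule}
\Pp(\alpha_{n+1}=\alpha_j\mid\cH_n)=\frac{n_j-x_j}{n}\,,\qquad
x_j=x(J,\Gamma,\alpha_j)\,.
\end{equation}

Write $W_j=w_\Gamma(\{\alpha_j\})$ and $R_j=1-W_1-\dots-W_j$, with $R_0=1$.
Consider the event that $\alpha_1,\dots,\alpha_k$ are distinct. A monomial in
$W_1,\dots,W_k$ is the probability of a prescribed sequence of repetitions
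among later replicas. Iterating (\ref{rule}) therefore gives, on this event,
\[
\E\Big[\prod_{j=1}^kW_j^{m_j}\,\Big|\,\cH_k\Big]
=\frac{\prod_{j=1}^k(1-x_j)_{m_j}}{(k)_{m_1+\dots+m_k}}\,,
\]
where $(a)_m=a(a+1)\cdots(a+m-1)$. These moments identify the conditional law
of $(W_1,\dots,W_k,R_k)$ as
\begin{equation}\label{dir}
{\rm Dirichlet}(1-x_1,\dots,1-x_k,\;x_1+\dots+x_k)\,,
\end{equation}
where a zero parameter means a zero coordinate. If $x_1=0$, then $W_1=1$. If
$x_1>0$, then $R_k>0$ for every $k$, so infinitely many distinct pairs appear.

Suppose $x_1>0$. Under (\ref{dir}) the ratios $Y_j=W_j/R_{j-1}$ are
independent, with laws ${\rm Beta}(1-x_j,\;k-j+x_1+\dots+x_j)$. Now replace
$\alpha_1,\dots,\alpha_k$ by the first $k$ {\it distinct\/} pairs in the sample.
Given $(J,\Gamma)$, their law on distinct $k$-tuples has density
\[
\prod_{j<k}R_j^{-1}=\prod_{j<k}(1-Y_j)^{-(k-j)}
\]
with respect to $w_\Gamma^{\otimes k}$. This factor preserves independence and
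removes $k-j$ from the second parameter. The resulting laws do not depend on
$k$, so by martingale convergence we may condition on the whole sequence of
pairs and exponents. We have proved:

\stmt{Theorem 2} Consider any metastate of the EA model with $d\ge2$,
$0<\beta<\infty$ and continuous $\nu$. List the distinct pairs in an i.i.d.\
sample from $w_\Gamma$ in order of appearance. Let $W_1,W_2,\dots$ be their
weights and $x_1,x_2,\dots$ their exponents (\ref{exponent}). If $x_1=0$, then
$\Gamma$ is a single pair. Otherwise the list is infinite, and
\[
W_j=Y_j\prod_{i<j}(1-Y_i)\,,
\]
where, conditionally on $J$ and on all the listed pairs and exponents, the
$Y_j$ are independent with
\[
Y_j\sim{\rm Beta}(1-x_j,\;x_1+\dots+x_j)\,.
\]
(If $x_j=1$, then $Y_j=0$.)

\medskip

Independent ratios $Y_j\sim{\rm Beta}(1-x,jx)$ give the size-biased ordering of
${\rm PD}(x)$~\cite{PY97}. So when all the exponents equal some $x\in(0,1)$,
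the ranked weights are ${\rm PD}(x)$. Given $x$, they are then independent of
the couplings and of the listed pairs.

The same conclusion holds within any one exponent, whether or not others are
present. Let $A\in\cM_1$, and let $p$ be the $w_\Gamma$-measure of $A$. On
$\{p>0\}$, keep only the replicas that lie in $A$. Given $(J,\Gamma)$, the number
kept among the first $n$ is binomial, and is independent of the sequence of
kept pairs. Writing $b_n={n\choose m}p^m(1-p)^{n-m}$, we have
\[
\sum_{n\ge m}b_n=\frac1p\,,\qquad\sum_{n\ge m}\frac{b_n}{n}=\frac1m\,.
\]
Take a robust function $G$ of the first $m$ kept replicas. Let $W_j$, $x_j$ and
$n_j$ now refer to the $j$th of them, with $n_j$ its multiplicity among these
$m$. Apply (\ref{rule}) on the event that exactly $m$ of the first $n$ replicas
are kept, and sum over $n$. This gives
\[
\E\big[1_{\{p>0\}}\,G\,\big(W_j/p-(n_j-x_j)/m\big)\big]=0\,,
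\]
which is (\ref{rule}) for the kept sequence. Since Theorem~2 was derived from
(\ref{rule}) alone, we obtain:

\stmt{Corollary} For $A\in\cM_1$, Theorem~2 holds with the same exponents for
$w_\Gamma$ conditioned on $A$, whenever $A$ has positive weight. In particular,
if the pairs with a given exponent $x\in(0,1)$ have positive total weight,
their ranked relative weights are ${\rm PD}(x)$.

\medskip

The corollary contains the theorem of~\cite{NS05}, for every continuous $\nu$.
The set $\{\bar w_J(\{\alpha\})\ge\epsilon,\ x>0\}$ is macroscopic by
Lemma~3(a). It contains at most $1/\epsilon$ pairs, so it must have weight zero.
An atom of $\bar w_J$ can therefore occur only as the whole of $\Gamma$.

\section{Remaining Possibilities}
\label{sec:open}

Our theorems do not say which case of Theorem~1 occurs at a given $(\beta,d)$.
They concern only the pure states seen by metastates. The proof of Theorem~1
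also uses the symmetry and strong log-concavity of the Gaussian, and does not
cover general $\nu$.

We have not shown that the exponent is constant, as it is for the
indecomposable mixed $p$-spin metastates of~\cite{Read24}. The zero-one law of
Theorem~1 does not apply, because $x$ may depend on $\Gamma$ as well as on
$(J,\alpha)$. Theorem~2 does reduce the question to a single scalar identity.
Put $M_k=\E\sum_\gamma w_\Gamma(\{\gamma\})^k$. Then $M_2=\E[1-x]$ and
$M_3=\frac12\E[(1-x)(2-x)]$, so
\[
2M_3-M_2-M_2^2={\rm Var}(x)\,.
\]
If the left side vanishes and $0<M_2<1$, the entire weight sequence is
${\rm PD}(1-M_2)$. We conjecture that it always vanishes for Gaussian couplings.

Ultrametricity also remains open for the EA model. Lemma~6 detects the atoms of
a signed measure, and this is enough to isolate one pure state. To isolate a
cluster of states in the same way, one would need to control the continuous
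part of that measure.

\end{document}
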